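# Simultaneous uniformization beyond quasi-Fuchsian space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study pairs of complex projective structures on a closed surface of genus $g$ that share their holonomy. For any two oppositely oriented Riemann surfaces, we prove a Weyl law for the number of such pairs. We show that the space of oppositely oriented pairs has exactly $2^{2g}+1$ connected components ($33$ if $g=2$), and that Bers' simultaneous uniformization theorem fails on every component except quasi-Fuchsian space. For arbitrary orientations, we prove Baba's conjecture that the intersection of two holonomy varieties accumulates on the whole Thurston boundary.

## 1. Introduction

Let $S$ be a closed oriented surface of genus $g\ge2$, and put $n=3g-3$. Let $T$ and $\bar T$ be the Teichmüller spaces for the two orientations. Let $\mathcal X$ be the $\mathrm{PSL}_2\mathbb C$ character variety, which has dimension $2n$.

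A projective structure on $X\in T\cup\bar T$ is given by the ratio of two solutions of $y''=qy$ in the uniformizing coordinate, where $q\in Q(X)$ is a holomorphic quadratic differential. The holonomies of these structures form an $n$-dimensional submanifold $\mathcal H_X\subset\mathcal X$. A point $\rho\in\mathcal H_X\cap\mathcal H_Y$ determines differentials $q_1\in Q(X)$ and $q_2\in Q(Y)$. We measure its size by
$$r(\rho)=\|q_1\|+\|q_2\|,\qquad \|q\|=\int|q|.$$

Let $B$ be the space of pairs of projective structures with equal holonomy, the first positively and the second negatively oriented. Let $\Psi:B\to\mathcal T:=T\times\bar T$ record the two conformal structures. The fibre over $(X,Y)$ is $\mathcal H_X\cap\mathcal H_Y$. Bers' theorem says that quasi-Fuchsian space is a component of $B$ which $\Psi$ maps biholomorphically onto $\mathcal T$.

**Previous results.** Baba [Ba1] proved that $\mathcal H_X\cap\mathcal H_Y$ is discrete for $X\ne Y$, and that $\Psi$ is a complete local branched covering. He left open whether it ever ramifies. He also asked whether every, or even some, non-quasi-Fuchsian component is mapped biholomorphically.

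In [Ba2] he proved that $\mathcal H_X\cap\mathcal H_Y$ is infinite. He suggested that there may be infinitely many components. He conjectured that the intersection accumulates on the whole Thurston boundary in the Morgan–Shalen compactification.

Structures with real holonomy, which give points of $\mathcal H_X\cap\mathcal H_{\bar X}$, are well understood [F, G, Ta, SW, D1]; see [DW] for higher rank. For other pairs $(X,Y)$ I know of no earlier growth estimate.

**New results.** For $x=(X,Y)\in\mathcal T$, let $N(R,x)$ count the points of $\mathcal H_X\cap\mathcal H_Y$ with $r\le R$. Put
$$\mu_{t,x}=t^{-2n}\sum_{\rho\in\mathcal H_X\cap\mathcal H_Y}\delta_{(q_1,q_2)/t^2}.$$
Both counts use intersection multiplicities. Let $\Lambda_g$ be the Thurston measure of $\{\lambda:\mathrm{Ext}_X(\lambda)\le1\}$. It is independent of $X$ by a theorem of Mirzakhani (see [D3]).

**Theorem A (Weyl law).** *For every $x=(X,Y)\in\mathcal T$, the limit*
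$$c(x)=\lim_{R\to\infty}N(R,x)/R^{3g-3}$$
*exists. If $d$ is the Teichmüller distance from $X$ to $\bar Y$, then*
$$e^{-nd}\le \frac{c(x)}{(2/\pi^2)^n\Lambda_g}\le e^{nd}.$$
*For almost every $x$, the measures $\mu_{t,x}$ converge vaguely on $Q(X)\times Q(Y)$ as $t\to\infty$.*

**Theorem B (Components).** *The space $B$ has exactly $2^{2g}+1$ connected components if $g\ge3$, and exactly $33$ if $g=2$. Every component other than quasi-Fuchsian space meets every fibre of $\Psi$ in an infinite set, and $\Psi$ is ramified on it.*

**Theorem C (Baba's conjecture).** *Let $X\ne Y$ in $T\cup\bar T$ have arbitrary orientations. Let $U$ be an open subset of the Morgan–Shalen compactification that meets the Thurston boundary. There is $c>0$ such that, for all large $R$, the set $U$ contains at least $cR^{3g-3}$ transverse intersection points of $\mathcal H_X$ and $\mathcal H_Y$ with $r\le R$.*

We also show that every point of $\mathcal H_X\cap\mathcal H_{\bar X}$ is real, contrary to an expectation in [Ba2]. For equal orientations we prove no upper bound and do not count components. The proofs do not use the theorems of [Ba1, Ba2].

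### Conventions and background

Let $P$ and $\bar P$ be the spaces of marked projective structures for the two orientations. From now on we measure $q$ from a holomorphic section of $P\to T$ or $\bar P\to\bar T$. We write $q^F$ for the differential measured from the Fuchsian structure. The difference is a smooth section over Teichmüller space, so the theorems are unaffected.

Thus $E=P\times\bar P$ is a holomorphic vector bundle over $\mathcal T$, with projection $\Psi$ and fibre norm $r$. Let $D\subset E$ be the analytic set where $q_1$ or $q_2$ has a multiple zero or vanishes identically. We view $\mathcal T$ as a domain in $\mathbb C^{2n}$, with Lebesgue measure $dx$. All estimates are uniform over compact subsets of $\mathcal T$.

A *multicurve* is an isotopy class of finite, possibly empty, unions of disjoint essential simple closed curves. Parallel copies count as different components. Thurston measure is $\lim t^{-2n}\sum_M\delta_{M/t}$, summed over multicurves. We use the following facts; see [D2] for a survey.

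1. The holonomy map $\mathrm{Hol}$ is a local biholomorphism into the smooth locus of $\mathcal X$, and is injective on each $Q(X)$. Holonomies are non-elementary, so they have trivial centralizer and fix no point of $\mathbb H^3$. In particular, $B$ is a closed submanifold of $E$ of dimension $2n$.
2. Each measured foliation $\lambda$ is the horizontal foliation of a unique $\mathrm{HM}_X(\lambda)\in Q(X)$. This differential depends continuously on $(X,\lambda)$, and its norm is $\mathrm{Ext}_X(\lambda)$ [HM].
3. For each $X$ and $\lambda$, there is exactly one projective structure on $X$ of the form $\mathrm{Gr}_\lambda X'$ with $X'$ hyperbolic [SW]. It determines $\lambda$, by Thurston's parametrization. Its differential satisfies $\|4q-\mathrm{HM}_X(\lambda)\|\le C_X(1+\mathrm{Ext}_X(\lambda)^{1/2})$ [D1].
4. A structure in $P$ with the holonomy of a hyperbolic surface $X'\in T$ is $\mathrm{Gr}_{2\pi M}X'$ for a multicurve $M$. Its *real curves*, the preimage of $\mathbb{RP}^1$, form the multicurve $2M$ [G].

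## 2. An action functional

The following function is modelled on the renormalized volume of quasi-Fuchsian manifolds [KS].

**Proposition 2.1.** *There is a smooth function $h:B\to\mathbb R$ with*
$$dh=2\,\mathrm{Re}\Big(\int q_1^F\mu_1+\int q_2^F\mu_2\Big),\qquad h=r+O\big((1+r)^{2/3}\big).$$
*Here $\mu_1,\mu_2$ are Beltrami differentials for the variations of the two conformal structures.*

*Proof.* Fix a smooth trivialization of the universal curve over Teichmüller space.

**Step 1: a one-form.** Consider a smooth family of flat $\mathrm{PSL}_2\mathbb C$-bundles on $S$, each with a Hermitian metric, that is, an equivariant map $f:\tilde S\to\mathbb H^3$. In unitary frames write the connection as $d-\mathcal A$. The Hermitian part $\Phi$ of $\mathcal A$ is a constant multiple of $df$. Define a one-form on the parameter space by
$$\vartheta=\mathrm{Im}\int_S\mathrm{tr}(\Phi\wedge\dot{\mathcal A}).$$
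By flatness, $\Phi$ is closed for the unitary part of the connection. So $\vartheta$ is unchanged by parameter-dependent unitary gauge transformations. Moreover,
$$d\vartheta(\partial_1,\partial_2)=\mathrm{Im}\int_S\mathrm{tr}(\partial_1\mathcal A\wedge\partial_2\mathcal A).$$
This vanishes if the holonomy is constant along $\partial_1$, since then $\partial_1\mathcal A$ is exact and $\partial_2\mathcal A$ is closed.

Suppose the parameter space is a product with $[0,1]$, and the holonomy is independent of $s\in[0,1]$. Then every one-form $\alpha$ with $d\alpha=d\vartheta$ satisfies
$$\alpha|_{s=1}-\alpha|_{s=0}=d\int_0^1\alpha(\partial_s)\,ds.\tag{2.1}$$
Also, $\vartheta(\partial_s)$ is a constant multiple of $\mathrm{Im}\int\mathrm{tr}(\xi\,\Phi\wedge\Phi)$, where the Hermitian matrix $\xi$ represents $\partial_sf$. Hence $\int_0^1\vartheta(\partial_s)\,ds$ is a constant multiple of the signed volume swept out by the image of a fundamental domain.

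**Step 2: projective structures.** Take a projective structure with local equation $y''=Qy$, and a conformal metric $e^{2\varphi}|dz|^2$. Declare the components $(e^{-\varphi/2}(y'+\varphi_zy),\,e^{\varphi/2}y)$ to be unitary. Then $\mathcal A$ has imaginary diagonal, and its lower and upper off-diagonal entries are
$$a=e^\varphi dz,\qquad b=e^{-\varphi}(\hat Q\,dz+\kappa\,d\bar z),$$
where $\hat Q=Q+\varphi_{zz}-\varphi_z^2$ and $\kappa=\varphi_{z\bar z}$. We have
$$2\,\mathrm{tr}(\Phi\wedge\dot{\mathcal A})=(b+\bar a)\wedge\dot a+(a+\bar b)\wedge\dot b.$$
It follows that $\vartheta=\alpha+dG$, where
$$\alpha=\mathrm{Im}\int b\wedge\dot a=-2\,\mathrm{Re}\int\hat Q\mu+2\int\kappa\dot\varphi,$$
$$G=\mathrm{Im}\int\Big(\frac{\bar a\wedge a+\bar b\wedge b}4+\frac{a\wedge b}2\Big)=\int\Big(\frac{e^{2\varphi}+e^{-2\varphi}(|\hat Q|^2-\kappa^2)}2-\kappa\Big).$$
Here $2\dot\varphi$ denotes the logarithmic derivative of the area form.

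For the hyperbolic metric, $\hat Q=q^F$, $\kappa=e^{2\varphi}/4$, and the total area is constant. So in that case $\alpha=-2\,\mathrm{Re}\int q^F\mu$. Now multiply the hyperbolic metric by $e^{2su}$, where $u$ depends smoothly on the projective structure. By (2.1), at $s=1$ we get
$$\vartheta=-2\,\mathrm{Re}\int q^F\mu+d(G+L),\qquad L=\int\big(2\kappa_{\rm hyp}u-|u_z|^2\big).\tag{2.2}$$

**Step 3: choice of metric.** Use hyperbolic pointwise norms, and put
$$\tau=\Big(1+\int|q|^2\,dA\Big)^{1/2},\qquad e^{4u}=|q|^2+\tau^{4/3}.$$
Then $\tau\asymp1+\|q\|$. The differential $q$ and its first two covariant derivatives are $O(\tau)$. Therefore
$$e^{2u}\ge\tau^{2/3},\qquad e^{2u}=|q|+O(\tau^{2/3}),\qquad|\nabla u|^2+|\nabla^2u|=O(\tau^{2/3}).$$
So $\hat Q=q+O(\tau^{2/3})$ and $\kappa=O(\tau^{2/3})$. This gives
$$G+L=\|q\|+O(\tau^{2/3}).$$
The metric induced by $f$ is a constant multiple of $|a+\bar b|^2$, so $|df|=O(\tau^{1/2})$. Its area density is a constant multiple of
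$$\big|e^{2\varphi}+2\kappa+e^{-2\varphi}(\kappa^2-|\hat Q|^2)\big|,$$
which is $O(\tau^{2/3})$.

**Step 4: comparing the two structures.** A point of $B$ now gives two maps $f_1,f_2$, equivariant for the same representation. Join them by the geodesic homotopy, and put $V=\int_0^1\vartheta(\partial_s)\,ds$. For the second structure, the right side of (2.2) changes sign because the orientation is reversed. By (2.1),
$$h=G_1+L_1+G_2+L_2+V$$
has the required differential.

The volume form of $\mathbb H^3$ has a bounded primitive. By the formula for Jacobi fields, the geodesically ruled surface between two curves has area at most the sum of their lengths. Apply Stokes' theorem to a fundamental polygon times $[0,1]$. Step 3 gives $V=O(\tau_1^{2/3}+\tau_2^{2/3})$. ∎

Give $\mathcal T$ the maximum $d_{\mathcal T}$ of the two Teichmüller metrics.

**Corollary 2.2.** *The map $(\Psi,h):B\to\mathcal T\times\mathbb R$ is proper, and $\Psi|_B$ has discrete fibres. As $R\to\infty$,*
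$$N(R,x)\le N\big(e^{2d_{\mathcal T}(x,x')+o(1)}R,\;x'\big).\tag{2.3}$$
*The same inequality holds for the count within any one component of $B$.*

*Proof.* Properness follows from the estimate for $h$. Since $dh$ vanishes along fibres, each irreducible component of a fibre is a compact analytic subset of a vector space, hence a point. Thus $\Psi|_B$ is locally a finite branched covering. Its local degrees are the intersection multiplicities.

Suppose $f$ is smooth on $B$ and $\Psi$ is proper on its support. Then the fibre sum $\Psi_*f$ is continuous. By Stokes' theorem on $B$, its distributional derivatives are $\Psi_*(\partial_jf)$. Here and below, $\partial_j$ and $\nabla$ are taken in the real coordinates of $\mathcal T$, off the ramification locus.

Take $f=\chi(h/R)$, with $\chi$ smooth and nonincreasing, equal to $1$ on $(-\infty,1-\epsilon]$ and to $0$ on $[1,\infty)$. Proposition 2.1 gives
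$$\|d_x\Psi_*f\|\le(2+o(1))\,R\,\partial_R\Psi_*f.$$
Mollify, integrate along a geodesic from $x$ to $x'$, and let $\epsilon\to0$. This gives (2.3). The argument applies to each component separately. ∎

## 3. The fibre over $(X,\bar X)$

Let $C_M$ be the projective structure on $X$ obtained by grafting along $\pi M$. Its holonomy lies in $\mathrm{PGL}_2\mathbb R$.

**Proposition 3.1.** *The fibre of $B$ over $(X,\bar X)$ consists exactly of the pairs $(C_M,\bar C_M)$, for multicurves $M$. Each has multiplicity one.*

*Proof.* A point of the fibre gives two equations $y''=Q_1y$ and $\tilde y''=Q_2\tilde y$ on $X$ with complex conjugate projective holonomies. For corresponding bases of solutions, put
$$u=y_1\overline{\tilde y_2}-y_2\overline{\tilde y_1}.$$
Up to sign, $u$ is a well-defined density of weight $(-\frac12,-\frac12)$ on $X$. It vanishes on no open set. It satisfies $u_{zz}=Q_1u$ and $\bar u_{zz}=Q_2\bar u$.

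Let $p=Q_1-Q_2\in Q(X)$. Then $(\bar uu_z-u\bar u_z)\,\bar p\,d\bar z$ is a global one-form, with exterior derivative $|p|^2|u|^2dz\wedge d\bar z$. By Stokes' theorem, $p=0$.

So the holonomy $\rho$ is conjugate to $\bar\rho$, and commutes with an anti-Möbius map. This map is an involution because the centralizer is trivial. It is a reflection because $\rho$ fixes no point of $\mathbb H^3$. We may therefore assume that $\rho$ takes values in $\mathrm{PGL}_2\mathbb R$.

The rest is classical [F, G]. The real curves form a compact one-manifold. The metric $|dz|/|\mathrm{Im}\,z|$ makes each complementary component a complete hyperbolic surface with these curves as ideal boundary. No component is a disc, since its neighbour would also be a disc. So each real curve bounds two funnels, which together form a grafting cylinder of height $\pi$. Hence the structure is some $C_M$.

In projective charts with real transition maps, the tangent vectors to $\mathcal H_X$ are the cohomology classes of
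$$\omega_p=p(z)\begin{pmatrix}z&-z^2\\1&-z\end{pmatrix}dz,\qquad p\in Q(X).$$
The tangent vectors to $\mathcal H_{\bar X}$ are their conjugates. If $[\omega_p]=[\bar\omega_{p'}]$, then
$$0=\int\mathrm{tr}(\omega_p\wedge\bar\omega_p)=4\int|p|^2(\mathrm{Im}\,z)^2\,dz\wedge d\bar z.$$
So $p=0$, and the intersection is transverse. ∎

Let $x_0=(X,\bar X)$. By Fact 3, $\mu_{t,x_0}$ converges to the image $\mu_{x_0}$ of Thurston measure under
$$\lambda\mapsto\tfrac{\pi^2}4\big(\mathrm{HM}_X(\lambda),\overline{\mathrm{HM}_X(\lambda)}\big).$$
Almost every foliation has only three-pronged singularities and no saddle connections. Hence
$$\mu_{x_0}(D)=0,\qquad N(R,x_0)\sim(2/\pi^2)^n\Lambda_gR^n.\tag{3.1}$$
Together with (2.3), this already gives $N(R,x)\asymp R^n$, locally uniformly in $x$.

## 4. The components: proof of Theorem B

For a multicurve $M$, the pairs
$$\big(\mathrm{Gr}_{\theta M}Y,\ \overline{\mathrm{Gr}_{(2\pi-\theta)M}Y}\big),\qquad Y\in T,\quad 0\le\theta\le2\pi,$$
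lie in a single component $B_M$ of $B$. By Corollary 2.2 and Proposition 3.1, every component has this form.

Write $M\sim M'$ if $B_M=B_{M'}$. The Bers section has open and closed image. So $B_\emptyset$ is quasi-Fuchsian space, and $\emptyset$ is equivalent to nothing else. It remains to classify nonempty multicurves up to $\sim$.

### Two moves

The next lemma grafts along a spiralling curve, as in [I, CDF], but does so continuously.

**Lemma 4.1.** *On a hyperbolic surface $Y$, let a simple closed geodesic $\gamma$ cross a geodesic multicurve $A$, with all angles less than $\pi/4$. Let $M$ be obtained from $A\cup\gamma$ by resolving each crossing so that the strands continue nearly straight. Then*
$$\big(\mathrm{Gr}_{2\pi A}Y,\ \overline{\mathrm{Gr}_{2\pi\gamma}Y}\big)\in B_M.$$

*Proof.* The universal cover of $C=\mathrm{Gr}_{2\pi A}Y$ is obtained from $\mathbb H^2$ by inserting, along each lift $l$ of each component of $A$, a sphere slit along $l$.

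Normalize a lift of $\gamma$ to be $i\mathbb R_+$, and suppose $l$ crosses it at $p$. Since the crossing is not perpendicular, $|z|$ is strictly monotone along $l$. So the circle $|z|=|p|$ gives an arc across the inserted sphere, from one side of the slit to the other. Inserting these arcs into $\gamma$ gives a closed curve $\gamma^*$ on $C$.

We check that $\gamma^*$ is simple. For this, normalize $l$ to be $i\mathbb R_+$, and write the endpoints of a geodesic crossing it as $-e^{v+s}$ and $e^{v-s}$. Two such geodesics have disjoint closures exactly when $|s-s'|<|v-v'|$. The angle hypothesis says that $|\sinh s|>1$ for lifts of $\gamma$.

The perpendicular geodesic at the crossing point has parameters $(v,s^*)$, where $\sinh s\,\sinh s^*=-1$. The map $s\mapsto s^*$ is $1$-Lipschitz on $\{|\sinh s|>1\}$. So the perpendiculars to distinct lifts of $\gamma$ have disjoint closures. The circles containing them are then disjoint, as required.

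Return to the first normalization, and put $w=\log z$. The curve $\gamma^*$ develops to a staircase, with a vertical step $\pm2\pi i$ at each crossing. The step is upward exactly when $|z|$ increases along $l$ from left to right. Tilt the steps slightly, so that $\gamma^*$ stays simple and develops to a graph $\mathrm{Im}\,w=\phi(\mathrm{Re}\,w)$.

Cut $C$ along $\gamma^*$ and insert the annulus covered by the strip
$$\phi(\mathrm{Re}\,w)\le\mathrm{Im}\,w\le\phi(\mathrm{Re}\,w)+\theta.$$
This gives a path $C_\theta$ in $P$, marked by collapsing the vertical segments of the strip. Its holonomy is that of $Y$ bent by $\theta$ along $\gamma$. Thus $(C_\theta,\overline{\mathrm{Gr}_{(2\pi-\theta)\gamma}Y})$ is a path in $B$ ending at $(C_{2\pi},\bar Y)$.

We compute the real curves of $C_{2\pi}$. Outside the strip they are the arcs of $2A$. Inside it they lie on the lines $\mathrm{Im}\,w\in\pi\mathbb Z$. Between steps there are two such lines, parallel to $\gamma^*$. At an upward step they leave through the lower boundary, and two new lines enter through the upper boundary. At a downward step the boundaries exchange roles. The real curves therefore form $2M$. By Fact 4, $C_{2\pi}=\mathrm{Gr}_{2\pi M}Y$. ∎

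For fixed $A$ and $\gamma$, the pairs $(\mathrm{Gr}_{2\pi A}Y,\overline{\mathrm{Gr}_{2\pi\gamma}Y})$ with $Y\in T$ form a connected set. Hence all resolutions arising from different $Y$ in Lemma 4.1 are equivalent. This gives two moves.

**The shift move.** Let $\gamma$ meet $M$ minimally, in $k>0$ points. Cut along $\gamma$ and reglue with the $k$ strand ends shifted cyclically by two places. The result is equivalent to $M$.

To see this, let $A$ be $M$ shifted by one place. After a long twist of $Y$ along $\gamma$, all crossings of $A$ with $\gamma$ have small angles and lean the same way. The two directions of twisting give $A$ shifted by $+1$ and by $-1$.

In particular, the square of any Dehn twist preserves every equivalence class. The twist about $\gamma$ itself preserves the class of $M$ when $i(M,\gamma)$ is even.

**The band move.** Let $a,b$ be distinct components of $M$. Suppose a complementary region contains a four-holed sphere with essential boundary curves $a,b,c,d$, where neither $c$ nor $d$ is isotopic to $a$ or $b$. Then, up to equivalence, $a+b$ can be replaced by a single curve separating $\{a,b\}$ from $\{c,d\}$ in this subsurface.

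To see this, cut the four-holed sphere along two arcs from $a$ to $b$ that together separate $c$ from $d$. Give it a hyperbolic structure in which these arcs are very short and are fixed by a reflection exchanging $c$ and $d$. Eight congruent right-angled pentagons give such a structure, with $\ell_a=\ell_b$ and $\ell_c=\ell_d$. It therefore extends to $S$.

Let $\alpha$ be the geodesic crossing each arc once and separating $\{a,c\}$ from $\{b,d\}$. Let $\gamma$ be its mirror image. They cross exactly on the two arcs. The angles are small, because both geodesics pass between $a$ and $b$ there without meeting them. The nearly straight resolution of $\alpha\cup\gamma$ is $a+b$.

After a long twist along $\gamma$, the resolution is instead a single curve separating $\{a,b\}$ from $\{c,d\}$. Apply Lemma 4.1 with $A=M-a-b+\alpha$.

### Reduction

**Lemma 4.2.** *Every nonempty multicurve is equivalent to a single curve or, if $g=2$, to a union of two or three non-isotopic nonseparating curves.*

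*Proof.* Choose $M$ with the fewest components in its class, and assume it has at least two. Form a graph whose vertices are the non-annular complementary regions. Its edges are the families of parallel components, weighted by their number. Three applications of the shift move restrict this graph.

(i) A closed walk without repeated edges, of total weight $k$, is realized by a simple curve $\gamma$ crossing each of those $k$ components once. The shift replaces them by $\gcd(k,2)$ components. So $k\le2$.

(ii) Take an embedded path of total weight $k$. Let $\gamma$ run along it and back, turning along an essential arc in each end region. There are no bigons. After the shift, the components correspond to the orbits of $j\mapsto1-j$ and $j\mapsto j+4$ on $\mathbb Z/2k$. There are $\gcd(k,2)$ orbits, so again $k\le2$.

(iii) Suppose a loop of weight $v$ meets a non-loop edge of weight $u$. By (i) and (ii), $u,v\le2$. Let $\gamma$ cross the edge, go round the loop, return, and close up along an essential arc. The $2u+v$ crossings consist of $u$ strands, then $v$ strands, then the first $u$ in reverse order. Tracing the shifted strands gives one component, or two if $u=v=2$. This is fewer than $u+v$. So there are no loops unless there is only one vertex.

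Suppose there is one vertex. By (i), $M=2a$, or $M=a+b$ with $a\cup b$ nonseparating. The band move reduces $M$, except for $a+b$ in genus two.

Suppose there are several vertices. The band move applies to any region with at least two boundary components and Euler characteristic at most $-2$. So each region is a pair of pants or has only one boundary component. Call a region of the second kind a leaf.

If there are two leaves, they are joined by a path of weight two. Apply the shift in (ii), using nonseparating arcs in both leaves. This keeps the number of components. It merges the leaves into one region with two boundary components and Euler characteristic at most $-2$. The band move now applies, a contradiction.

If there is at most one leaf, the graph contains a cycle. By (i), the cycle consists of two edges joining two pairs of pants. Their third edges must coincide, or else (i) or (ii) fails. Then $g=2$ and $M$ consists of three nonseparating curves. ∎

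### Counting the classes

The spaces $P$ and $\bar P$ are contractible. So their holonomies lift continuously to $\mathrm{SL}_2\mathbb C$, and we choose the lifts to agree on Fuchsian pairs. On $B$, the two lifts differ by a locally constant element of $H^1(S;\mathbb Z/2)$. Rotation by $2\pi$ lifts to $-I$, so on $B_M$ this element is dual to $[M]\in H_1(S;\mathbb Z/2)$. Hence $[M]$ is an invariant of $\sim$.

**Genus $g\ge3$.** Squares of Dehn twists generate the level-two mapping class group [Hu]. This group is transitive on the nonseparating curves in each nonzero mod $2$ class, so those curves are equivalent.

Every Dehn twist preserves the class of a separating curve. So separating curves of the same genus are equivalent. For $1\le j\le g-2$, take a bounding pair whose sides have genera $j$ and $g-1-j$. Band moves on its two sides give curves cutting off genus $j$ and genus $j+1$. Thus all separating curves are equivalent, and there are $2^{2g}$ nonempty classes.

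**Genus $2$.** The hyperelliptic involution preserves every projective structure. Its lift fixing a given lift of a Weierstrass point acts by an elliptic involution, which is determined by the holonomy. Each of the two developing maps sends its Weierstrass point to one of the two fixed points. So the set of Weierstrass points at which they agree is locally constant on $B$.

For $(C_M,\bar C_M)$, this set consists of the Weierstrass points on the real curves. It is empty for a separating curve. It has size $2$, $4$ or $6$ for one, two or three non-isotopic nonseparating curves. All $32$ even subsets occur.

The stabilizer of such a subset in the mapping class group is generated by the hyperelliptic involution, squares of twists, and twists inducing transpositions that preserve the subset. Twists of the last kind are about curves meeting $M$ evenly. So the subset determines the class, and there are $32$ nonempty classes.

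**Ramification.** Every nonempty class is infinite, since it is invariant under squares of twists. By Corollary 2.2, the corresponding component meets every fibre in an infinite set.

Suppose $\Psi$ were unramified on it. The bound $|dh|\le C(1+|h|)$ and the properness of $(\Psi,h)$ would allow all paths to be lifted. The component would then cover the simply connected space $\mathcal T$, and so have degree one. This contradiction completes the proof of Theorem B. ∎

## 5. Periodic charts at infinity

We now show that, far out in a direction with simple zeros, holonomy is an exactly periodic function of perturbed period coordinates. This is suggested by the WKB description in [GMN] and by the grafting cocycles of [Ba1].

Let $q^0$ have simple zeros, and let $\Sigma$ be the double cover on which $\sqrt{q^0}$ is a one-form. Call a loop in $\Sigma$ *positive* if it avoids the zeros and $\mathrm{Re}\sqrt{q^0}$ is positive on its tangent vectors. We use the same name for its image in $S$. In this section, "near $q^0$" includes differentials on nearby Riemann surfaces.

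**Lemma 5.1.** *Let $\gamma$ be positive. For $q$ near $q^0$ and $t$ large,*
$$\mathrm{tr}^2\,\mathrm{Hol}(t^2q)(\gamma)=4\cosh^2W_\gamma(t^2q),\qquad W_\gamma(t^2q)=t\int_\gamma\sqrt q+O(1/t),$$
*where $W_\gamma$ is holomorphic.*

*Proof.* In the coordinate $\zeta=t\int\sqrt q$ along $\gamma$, the equation becomes $y''=(1+\varepsilon)y$ with $\varepsilon=O(t^{-2})$. Also $\mathrm{Re}\,d\zeta\ge c|d\zeta|$ along $\gamma$.

The function $v=y'/y-1$ satisfies $v'=\varepsilon-2v-v^2$. So a disc $|v|\le Ct^{-2}$ is forward invariant, and the return map has a fixed point in it. The corresponding solution has multiplier $\exp\int_\gamma(1+v)\,d\zeta$. This gives the estimate. The resulting solution $W_\gamma$ of the trace equation is simple and locally unique, hence holomorphic. ∎

**Lemma 5.2** (cf. [Ca]). *Positive loops span $H_1(\Sigma;\mathbb R)$.*

*Proof.* By Poincaré recurrence for the horizontal flow, some orbit runs from just ahead of a given regular point to just behind it. So every regular point lies on a positive loop. Lying on a common positive loop is then an equivalence relation with open classes. Hence any two regular points are equivalent.

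If a closed form vanishes on all positive loops, integrating it along positive paths from a base point defines a primitive. ∎

Choose positive loops $\gamma_1,\dots,\gamma_{2n}$ giving a basis of the dual of the anti-invariant cohomology $H^1_-(\Sigma;\mathbb R)$. Then $Z(q)=(\int_{\gamma_j}\sqrt q)_j$ is a system of period coordinates near the ray through $q^0$. Put
$$W=(W_{\gamma_j})_j,\qquad \mathrm{Tr}=(\mathrm{tr}^2\gamma_j)_j:\mathcal X\to\mathbb C^{2n}.$$
A *truncated cone* is the intersection of an open convex cone with a half-space $\{\lambda>t_0\}$, where the linear form $\lambda$ is positive on the cone.

**Proposition 5.3.** *There are an integer $k\ge1$, a truncated cone $\Gamma\subset\mathbb R_{>0}^{2n}$ around the direction $\mathrm{Re}\,Z(q^0)$, and a local biholomorphism $\sigma:\Gamma+i\mathbb R^{2n}\to\mathcal X$ such that:*

- *$\sigma$ is periodic under $2\pi ik\mathbb Z^{2n}$;*
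- *$\mathrm{Tr}\,\sigma(w)=(4\cosh^2w_j)_j$;*
- *$\mathrm{Hol}(t^2q)=\sigma(W(t^2q))$ for $q$ near $q^0$ and $t$ large.*

*Proof.* By Lemma 5.1 and Cauchy's estimates, $dW/dZ$ tends to the identity at infinity in a cone. So $W$ is injective on a truncated cone. Its image contains a convex set
$$\Omega=\big\{w:\ \lambda(\mathrm{Re}\,w)>t_0,\ \ |w-\lambda(\mathrm{Re}\,w)Z(q^0)|_\infty<\delta\lambda(\mathrm{Re}\,w)\big\}.$$
Here $\lambda(\mathrm{Re}\,Z(q^0))=1$, and the norm is the maximum over real and imaginary parts of the coordinates. Put $\sigma=\mathrm{Hol}\circ W^{-1}$ on $\Omega$.

The map $\mathrm{Tr}$ is a morphism between varieties of dimension $2n$. So its generic fibre has at most some finite number $m$ of points. For a basis vector $e_j$, the $m+1$ points $\sigma(w+2\pi ile_j)$, $0\le l\le m$, lie in one fibre. Two of them must coincide for all $w$ in some open set.

By analytic continuation and convexity, $\sigma(w+2\pi ike_j)=\sigma(w)$ with $k=m!$, whenever both arguments lie in $\Omega$. The imaginary slices of $\Omega$ are cubes, with side greater than $2\pi k$ if $t_0$ is large. So $\sigma$ extends periodically to the tube over $\Gamma=\mathrm{Re}\,\Omega$. ∎

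## 6. The Weyl law: proof of Theorem A

Put $h_t=h/t^2$. For continuous $\chi:\mathbb R\to\mathbb R$ vanishing near $+\infty$, put
$$F_t^\chi=t^{-2n}\Psi_*\chi(h_t).$$
Proposition 2.1 and the bound $N(R,x)=O(R^n)$ give
$$F_t^\chi(x)=\int\chi(r)\,d\mu_{t,x}+o(1).$$
They also show that the $F_t^\chi$ are locally uniformly Lipschitz when $\chi$ is smooth. By approximation, they are locally equicontinuous for continuous $\chi$.

The averaged measures $\nu_t=\int\mu_{t,x}\,dx$ on $E$ have locally bounded mass. Let $\nu$ be their vague limit along any sequence $t\to\infty$ for which it exists.

### No mass on the discriminant

**Proposition 6.1.** $\nu(D)=0$.

*Proof.* Since $E$ is Stein, near any compact set we can write $D=\{\Delta=0\}$, with $\Delta$ a holomorphic vector-valued function and $|\Delta|<1/e$. Put $\psi=\log(-\log|\Delta|^2)$. For $b\in B$, write $\Delta_t(b)=\Delta(b/t^2)$ and $\psi_t(b)=\psi(b/t^2)$.

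By Proposition 2.1, $\partial_jh_t(b)=v_j(b/t^2)+o(1)$, where $v_j$ is continuous on $E$ and $|v_j|\le Cr$.

**Step 1: a transport equation on $D$.** We claim that for every smooth compactly supported $\phi(x,r)$,
$$\int_D(\partial_j\phi+v_j\partial_r\phi)\,d\nu=0.\tag{6.1}$$
We follow the cutoff argument of the Skoda–El Mir extension theorem.

Since $\log|\Delta|$ is plurisubharmonic, $-i\partial\bar\partial\psi\ge i\partial\psi\wedge\bar\partial\psi$. Multiply by $\eta^2$, with $\eta\in C_c^\infty(B)$, and by the $(2n-1)$-st power of the pulled-back Euclidean Kähler form of $\mathcal T$. Integration by parts and Cauchy–Schwarz give
$$\int_B\eta^2|\nabla\psi_t|^2\,\Psi^*dx\le4\int_B|\nabla\eta|^2\,\Psi^*dx.$$
To justify this across $D$, replace $|\Delta|^2$ by $|\Delta|^2+\delta$ and let $\delta\to0$. Choose $\eta=\eta_0(x,h_t)$, with $\eta_0=1$ on the support of $\phi$. The right side is then $O(t^{2n})$.

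Let $\beta$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. By Stokes' theorem,
$$t^{-2n}\int_B\partial_j\big(\phi(x,h_t)\,\beta(\psi_t/m)\big)\,\Psi^*dx=0.$$
The term containing $\beta'$ is $O(1/m)$, uniformly in $t$. Let $t\to\infty$ along the sequence, and then let $m\to\infty$. This proves (6.1).

**Step 2: propagation.** Fix a smooth nonincreasing $\chi$, equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[1,\infty)$. Write
$$\Psi_*\big(\chi(r/R)\,\nu|_D\big)=F(R,x)\,dx.$$
Both $F$ and $\partial_RF$ are locally bounded. By (6.1), $|\nabla_xF|\le CR\,\partial_RF$. Thus $F$ has a locally Lipschitz representative, and
$$F(R,x)\le F\big(C(x,x_0)R,\,x_0\big).$$
It remains to prove that $F(R,x_0)=0$ for all $R$ at one point $x_0=(X,\bar X)$.

**Step 3: the initial point.** By Proposition 2.1, $\partial h$ is the sum of a holomorphic form and the pullback of a smooth form on $\mathcal T$. So $-h+C|x-x_0|^2$ is plurisubharmonic over a neighbourhood of $x_0$. For $\epsilon>0$, the function
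$$t^{-2n}\,\Psi_*\big(R-h_t+Ct^{-2}|x-x_0|^2+\epsilon\log|\Delta_t|\big)_+$$
is therefore plurisubharmonic near $x_0$. Here the sum is taken over points with $h_t\le R+1$, and $\Delta$ is chosen on a sufficiently large compact set.

Apply the sub-mean inequality on a small ball $U$ centred at $x_0$. Let $t\to\infty$, and then $\epsilon\to0$. Since $\mu_{x_0}(D)=0$, we obtain
$$\int(R-r)_+\,d\mu_{x_0}\le\frac1{|U|}\int_{\Psi^{-1}U\setminus D}(R-r)_+\,d\nu.$$
By equicontinuity, the same average taken over all of $\Psi^{-1}U$ tends to the left side as $U$ shrinks. So the contribution of $D$ tends to zero. Hence $F(R/2,x_0)=0$ for every $R$. ∎

### Convergence off the discriminant

Let $O\subset E\setminus D$ be the open set of points having a neighbourhood on which $\mu_{t,x}$ converges vaguely, as $t\to\infty$, for every $x$.

**Proposition 6.2.** $\nu(E\setminus O)=0$.

*Proof.* The argument is a tropical limit, in the spirit of [Bab]. Work in a small neighbourhood of a point of $E\setminus D$, and put $p=2n$. Apply Proposition 5.3 to both factors, with a common $k$. We obtain maps $Z$ and $W$ to $\mathbb C^{2p}$, with $W(t^2e)/t\to Z(e)$.

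The rescaled manifold $B_t=\{e:t^2e\in B\}$ is locally given by $W(t^2e)\in\widehat B$, where
$$\widehat B=\{(w_1,w_2):\sigma_1(w_1)=\sigma_2(w_2)\}.$$
This is a closed $p$-dimensional submanifold of a tube, periodic under $2\pi ik\mathbb Z^{2p}$. On $\widehat B$, all the $4\cosh^2w_j$ are squared traces of a single representation. So $\exp\widehat B$ lies in an algebraic variety $V\subset(\mathbb C^*)^{2p}$ of pure dimension $p$.

**Volume bound.** Over a generic point of any coordinate $p$-plane, $\exp^{-1}V$ has $O(t^p)$ points of norm $O(t)$. By Wirtinger's formula, the volume of a complex submanifold is the sum of the volumes of its coordinate projections, with multiplicity. So $B_t$ has local volume $O(t^p)$.

The same argument gives volume $O((\delta+o(1))t^p)$ for the part where $\mathrm{Re}\,Z$ is within $\delta$ of a fixed real subspace of dimension less than $p$. Now $\nu_t$ is $t^{-p}$ times the volume of $B_t$, weighted by the bounded Jacobian of $\Psi|_{B_t}$. So the preimage under $\mathrm{Re}\,Z$ of such a subspace is $\nu$-null.

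**Sheets.** By Bergman's theorem [Be], all limits of $\log|\xi_i|/t_i$, with $\xi_i\in V$ and $t_i\to\infty$, lie in a finite union of real $p$-dimensional subspaces $S_\alpha$. Points with $\mathrm{Re}\,Z$ outside this union belong to $O$.

For each $\alpha$, split the coordinates as $w=(w',w'')$ so that $S_\alpha$ is the graph of a linear map $L_\alpha$. The projection $V\to(\mathbb C^*)^p$ is finite and unramified off the zero set of some nonzero Laurent polynomial.

Let $e$ be a point with $u=\mathrm{Re}\,Z(e)\in S_\alpha$. Discarding a $\nu$-null set, we may assume that $u'\neq0$, that $u$ lies on no other $S_\beta$, and that one monomial of this polynomial dominates in the direction $u'$.

Over the tube on a narrow truncated cone around $u'$, the polynomial has no zeros. There $\exp^{-1}V$ is a disjoint union of holomorphic graphs
$$w''=g_s(w')+2\pi ikm,\qquad m\in\mathbb Z^p,$$
with $s$ in a finite set. Each $\exp g_s$ is periodic under a finite-index sublattice of $2\pi i\mathbb Z^p$. So $g_s$ is a real-coefficient linear map $L_s$ plus a periodic map.

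Finiteness of the projection gives $\mathrm{Re}\,g_s=O(|\mathrm{Re}\,w'|)$. By interior estimates for harmonic functions, the second derivatives of $g_s$ are $O(1/|\mathrm{Re}\,w'|)$ on smaller cones. The derivative of the periodic part has mean zero over a period, so it tends to zero. Hence $g_s(tw')/t\to L_sw'$.

The graph of $L_s$ is therefore one of the $S_\beta$. If $L_s\ne L_\alpha$, the rescaled sheets eventually avoid a neighbourhood of $e$. If $L_s=L_\alpha$, then after narrowing the cone the sheets lie in the tube where $\widehat B$ is defined. Each is contained in $\widehat B$ or disjoint from it, independently of $m$.

Thus, near $e$, the set $B_t$ is a disjoint union
$$B_t=\bigsqcup_s\Theta_{t,s}^{-1}\big(2\pi ik\,t^{-1}\mathbb Z^p\big),\qquad \Theta_{t,s}\to\Theta:=Z''-L_\alpha Z'.$$
The finite index set is independent of $t$, and the holomorphic maps $\Theta_{t,s}$ converge uniformly.

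Where $(\Psi,\Theta)$ is a local biholomorphism, the integrals of test functions against $\mu_{t,x}$ are Riemann sums and converge. These points belong to $O$. Near the remaining points, the Jacobian of $\Psi|_{B_t}$ is arbitrarily small for large $t$. By the volume bound, they form a $\nu$-null set. Together with Proposition 6.1, this proves the claim. ∎

### Conclusion

Let $\mu_x$ be the limit of $\mu_{t,x}$ on $O$. By dominated convergence and Proposition 6.2, every subsequential limit of $\nu_t$ equals $\int\mu_x\,dx$.

Each subsequential limit of the equicontinuous family $F_t^\chi$ therefore equals $\int\chi(r)\,d\mu_x$ almost everywhere. Being continuous, this limit is unique. So $F_t^\chi(x)$ converges for **every** $x$.

Choose $\chi$ between the indicator functions of $(-\infty,1-\epsilon]$ and $(-\infty,1]$. Then
$$\limsup N(R,x)/R^n\le(1-\epsilon)^{-n}\liminf N(R,x)/R^n.$$
So $c(x)$ exists. Its bounds follow from (3.1) and (2.3), by comparing $x$ with $(X',\bar X')$, where $X'$ is the midpoint of $X$ and $\bar Y$.

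Finally, use a countable dense family of functions $\chi$. For almost every $x$, the limit of $\int\chi(r)\,d\mu_{t,x}$ equals $\int\chi(r)\,d\mu_x$ for all of them. So no limit measure has mass outside $O$, and $\mu_{t,x}\to\mu_x$ on the whole fibre. ∎

## 7. Baba's conjecture: proof of Theorem C

Choose a measured foliation $F$ with $[F]\in U$ that has only three-pronged singularities and no saddle connections. Such foliations are dense. For each $X'\in T\cup\bar T$, let $q_{X'}$ be the differential with vertical foliation $F$, measured by $|\mathrm{Re}\sqrt q|$.

Every nontrivial closed curve is homotopic to the image of a positive loop for $q_X$. Indeed, its flat geodesic has no vertical segment. At each zero it passes, one side contains exactly one vertical prong, and we push the curve off to that side.

By Lemma 5.1, if $q\to q_X$ and $t\to\infty$, the translation lengths of $\mathrm{Hol}(t^2q)$ divided by $t$ tend to $2i(F,\cdot)$; compare [D4]. Hence
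$$\mathrm{Hol}(t^2q)\in U\quad\text{for $q$ near $q_X$ and $t$ large.}\tag{7.1}$$

Since $F$ admits no Whitehead moves, its realizations on all surfaces $X'$ are isotopic. Transport $\gamma_1,\dots,\gamma_{2n}$ from $X$ to each $X'$. This identifies the spaces $H^1_-$. It also gives charts $\sigma_{X'}$ with the same map $\mathrm{Tr}$, defined on tubes around the same real direction.

**Lemma 7.1.** *There is $w_0\in\pi i\mathbb Z^{2n}$ such that $\sigma_Y(w)=\sigma_X(w+w_0)$ on the common tube.*

*Proof.* Suppose two of the charts satisfy $\sigma(w)=\sigma'(w')$ at one pair of points. The trace formula and the positivity of real parts give $w-w'\in\pi i\mathbb Z^{2n}$. The map $\mathrm{Tr}$ is locally injective at this representation. So the charts differ by this translation locally, and hence on their common tube.

Differing by such a translation is an equivalence relation on the charts. Nearby surfaces have equivalent charts, by continuity of $X'\mapsto q_{X'}$. So all charts over $T$ are equivalent, as are all charts over $\bar T$.

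By Fact 3, there are real structures $C_M$ arbitrarily far out and arbitrarily close to the direction $q_X$. Since $C_M$ and $\bar C_M$ share holonomy, the charts for $X$ and $\bar X$ are equivalent. ∎

Let $Z_1$ and $Z_2$ be the period maps restricted to neighbourhoods of $q_X$ in $Q(X)$ and of $q_Y$ in $Q(Y)$.

**Proposition 7.2.** *Arbitrarily near $(q_X,q_Y)$ there is a point at which the map*
$$\Theta(q_1,q_2)=Z_1(q_1)-Z_2(q_2)$$
*is a local biholomorphism and takes a value in $i\mathbb R^{2n}$.*

*Proof of Theorem C, given Proposition 7.2.* Near such a point, the maps
$$\Theta_t=t^{-1}\big(W_1(t^2q_1)-W_2(t^2q_2)\big)$$
converge to $\Theta$. For large $t$, they map a fixed neighbourhood biholomorphically onto a set containing a fixed ball centred on $i\mathbb R^{2n}$. That ball contains at least $ct^{2n}$ points of $t^{-1}(w_0+2\pi ik\mathbb Z^{2n})$.

By Lemma 7.1 and periodicity, each of these points gives a pair with $\mathrm{Hol}(t^2q_1)=\mathrm{Hol}(t^2q_2)$. The intersections are transverse because $d\Theta_t$ is invertible. They are distinct by Fact 1, lie in $U$ by (7.1), and have $r=O(t^2)$. ∎

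For equal orientations, Proposition 7.2 needs an algebraic fact about period maps.

**Lemma 7.3.** *For every $X$, there is a dense open set of $q\in Q(X)$ with the following property. If a smooth curve $q(s)$ in $Q(X)$ has $q(0)=q$ and $\frac{d^2}{ds^2}Z(q(s))=0$ at $s=0$, then $\dot q(0)\in\mathbb Cq$.*

*Proof.* Assume $q$ has simple zeros, and put $v=\dot q(0)$. The anti-invariant form
$$\partial_s^2\sqrt q=\frac{2q\ddot q-v^2}{4q^{3/2}}$$
on $\Sigma$ has no periods. Its poles are at the branch points and have order at most two. So it equals $d(\omega/\sqrt q)$ for a holomorphic one-form $\omega$ on $X$. Writing $K$ for the canonical bundle, we get
$$v^2-2(\omega q'-2\omega'q)=0\quad\text{in }H^0(K^4)/qH^0(K^2).\tag{7.2}$$

This equation is weighted homogeneous in $(v\bmod q,\ \omega)$. The nonzero $q$ for which it has a nonzero solution therefore form a Zariski closed set. It suffices to find one nonzero $q$, possibly with multiple zeros, for which there is none.

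Suppose $q$ has exactly $g$ double zeros $p_1,\dots,p_g$, that its other zeros are simple, and that $H^0(K(-\sum p_j))=0$. Reducing (7.2) modulo $z^2$ at $p_j$ gives $v(p_j)=\omega(p_j)=0$. So $\omega=0$. Then $v$ vanishes at every zero of $q$, and $v/q\in H^0(\mathcal O(\sum p_j))=\mathbb C$.

To construct such a $q$, take a nontrivial line bundle $L$ with $L^2\cong\mathcal O$. The system $|K\otimes L|$ is nonempty and has no multiple base point. Indeed, by Riemann–Roch, a multiple base point $x$ would give $L\cong\mathcal O(y-x)$ with $y\ne x$. It would also give two distinct pencils $|2x|$ and $|x+y|$ of degree two, which is impossible. By Bertini's theorem, some section $\theta$ of $K\otimes L$ has simple zeros.

Since $H^0(L)=0$, no nonzero holomorphic one-form vanishes at all these zeros. So we can select $g$ of them with the same property. Since $H^1(K\otimes L)=0$, the values of a quadratic differential at the zeros of $\theta$ can be prescribed independently. By the implicit function theorem, we can perturb $\theta^2$ so that the $g$ selected zeros stay double and the others split. ∎

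*Proof of Proposition 7.2.* The derivative of $Z_j$ maps the space of quadratic differentials isomorphically onto $H^{1,0}_-(\Sigma)$. So $\mathrm{Re}\,Z_j$ is a real local coordinate, and the image of $Z_j$ is a graph
$$\{u+iH_j(u)\},\qquad u\text{ near }u_0=\mathrm{Re}\,Z_1(q_X)=\mathrm{Re}\,Z_2(q_Y).$$
Each $H_j$ is real analytic and homogeneous of degree one. Its derivative $J_j=dH_j$ is the Hodge complex structure, which preserves the intersection form $\langle\,,\rangle$.

At the point corresponding to $u$, the kernel of $d\Theta$ is isomorphic to $\mathcal K=\ker(J_1-J_2)$. We must find $u$ near $u_0$ with $\mathcal K=0$.

For opposite orientations, the forms $\langle\xi,J_1\xi\rangle$ and $\langle\xi,J_2\xi\rangle$ are definite of opposite signs. So $\mathcal K=0$.

Now let the orientations agree, and suppose $\mathcal K\ne0$ throughout a ball about $u_0$. Put $G=H_1-H_2$. We show that $G=0$, and then that $X=Y$.

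**Step 1: $G=0$.** Pass to an open subset on which $dG$ has constant rank and $q_1$ has the property in Lemma 7.3. The space $\mathcal K$ is $J_1$-invariant, hence symplectic. Since $\langle dG\,\xi,\eta\rangle=-\langle\xi,dG\,\eta\rangle$, the image of $dG$ is the symplectic complement $\mathcal K^\perp$.

This image is the tangent space at $G(u)$ to the local image of $G$. So it is constant along local fibres of $G$, and so is $\mathcal K$. Thus each local fibre is open in an affine space $u+\mathcal K$.

Write $u=u^\perp+u^{\mathcal K}$, and suppose $u^{\mathcal K}\ne0$. Such points are dense in each local fibre. Along $u(s)=u^\perp+su^{\mathcal K}$, for $s$ near $1$, Euler's identity gives
$$H_1=J_1u^\perp+sJ_1u^{\mathcal K},\qquad\text{while}\qquad \partial_sH_1=J_1u^{\mathcal K}.$$
Since $J_1$ preserves both $\mathcal K$ and $\mathcal K^\perp$, the $\mathcal K^\perp$-component of $H_1$ is constant and its $\mathcal K$-component is proportional to $s$.

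So $Z_1$ is affine in $s$, with nonzero derivative in $\mathcal K\otimes\mathbb C$. By Lemma 7.3, this derivative is a multiple of $Z_1$. Thus $u\in\mathcal K$, and $G(u)=dG_u(u)=0$. By continuity and analyticity, $G$ vanishes on the whole ball.

**Step 2: $X=Y$.** Let $\phi:\Sigma_X\to\Sigma_Y$ be the lift of the marked homeomorphism identifying the vertical measured foliations. It preserves $\mathrm{Re}\sqrt q$.

Since $G(u_0)=0$, the forms $\phi^*\mathrm{Im}\sqrt{q_Y}$ and $\mathrm{Im}\sqrt{q_X}$ have equal periods. The difference of their primitives is therefore a continuous function $f$ on $\Sigma_X$. Normalize $f$ to be odd under the covering involution. It then vanishes at the zeros.

Move $\phi(z)$ along its vertical leaf by $-sf(z)$, for $0\le s\le1$. No regular point hits a zero. Indeed, each leaf has at most one singular endpoint, and the signed distance from it interpolates between two numbers of the same sign.

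This gives an equivariant homotopy from $\phi$ to a map that pulls $\sqrt{q_Y}$ back to $\sqrt{q_X}$. That map is holomorphic and has degree one. It descends to a marked isomorphism $X\cong Y$, contradicting $X\neq Y$. ∎

## References

[Ba1] S. Baba, *Bers' simultaneous uniformization and the intersection of Poincaré holonomy varieties*, Geom. Funct. Anal. 33 (2023), 1379–1453.

[Ba2] S. Baba, *Intersection number of holonomy varieties of $\mathbb{CP}^1$-structures*, arXiv:2502.11322.

[Bab] F. Babaee, *Dynamical tropicalisation*, J. Geom. Anal. 33 (2023).

[Be] G. Bergman, *The logarithmic limit-set of an algebraic variety*, Trans. Amer. Math. Soc. 157 (1971).

[Ca] E. Calabi, *An intrinsic characterization of harmonic one-forms*, in Global Analysis, Univ. Tokyo Press, 1969.

[CDF] G. Calsamiglia, B. Deroin, S. Francaviglia, *The oriented graph of multi-graftings in the Fuchsian case*, Publ. Mat. 58 (2014).

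[D1] D. Dumas, *The Schwarzian derivative and measured laminations on Riemann surfaces*, Duke Math. J. 140 (2007).

[D2] D. Dumas, *Complex projective structures*, in Handbook of Teichmüller Theory II, EMS, 2009.

[D3] D. Dumas, *Skinning maps are finite-to-one*, Acta Math. 215 (2015).

[D4] D. Dumas, *Holonomy limits of complex projective structures*, Adv. Math. 315 (2017).

[DW] P. Dimakis, R. Wentworth, *Discreteness of real $\mathrm{SL}_n$-opers*, arXiv:2610.07453.

[F] G. Faltings, *Real projective structures on Riemann surfaces*, Compositio Math. 48 (1983).

[G] W. Goldman, *Projective structures with Fuchsian holonomy*, J. Differential Geom. 25 (1987).

[GMN] D. Gaiotto, G. Moore, A. Neitzke, *Wall-crossing, Hitchin systems, and the WKB approximation*, Adv. Math. 234 (2013).

[HM] J. Hubbard, H. Masur, *Quadratic differentials and foliations*, Acta Math. 142 (1979).

[Hu] S. Humphries, *Normal closures of powers of Dehn twists in mapping class groups*, Glasgow Math. J. 34 (1992).

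[I] K. Ito, *Exotic projective structures and quasi-Fuchsian space, II*, Duke Math. J. 140 (2007).

[KS] K. Krasnov, J.-M. Schlenker, *On the renormalized volume of hyperbolic 3-manifolds*, Comm. Math. Phys. 279 (2008).

[SW] K. Scannell, M. Wolf, *The grafting map of Teichmüller space*, J. Amer. Math. Soc. 15 (2002).

[Ta] H. Tanigawa, *Grafting, harmonic maps and projective structures on surfaces*, J. Differential Geom. 47 (1997).
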